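\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PO}{PO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ort}{O}

\newcommand{\Ab}{\mathbb{A}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\dS}{\mathrm{dS}}

\newcommand{\abs}[1]{\left|#1\right|}
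\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\ip}[1]{\left\langle #1 \right\rangle}

\begin{document}

\title[Projective manifolds with Lorentzian holonomy]{Compact real projective manifolds whose holonomy preserves an ellipsoid}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Real projective manifolds, holonomy, grafting, projective maps, de Sitter space}

\begin{abstract}
We classify the compact real projective manifolds of dimension at least three whose holonomy preserves an ellipsoid. They are the hyperbolic manifolds, the sphere, projective space, and a family of Hopf manifolds. Nothing is assumed about the developing map, and the holonomy is not assumed to be discrete or faithful. In particular, the exotic projective structures with Fuchsian holonomy, which exist on every surface of genus at least two, have no analogue in higher dimensions. We also obtain an existence theorem for projective maps into hyperbolic manifolds.
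\end{abstract}

\maketitle

\section{Introduction}

A \emph{real projective manifold} is a manifold $M$ with an atlas of charts in $\Pb(\Rb^{d+1})$ whose transition functions are locally in $\PGL_{d+1}(\Rb)$. Continuing one chart along paths produces a \emph{developing map} $\wt{M} \to \Pb(\Rb^{d+1})$, which is equivariant with respect to a \emph{holonomy} homomorphism $\pi_1(M) \to \PGL_{d+1}(\Rb)$. All manifolds called $M$ or $N$ below are connected and without boundary.

The best understood examples are the \emph{proper convex} ones, for which the developing map is a diffeomorphism onto a bounded convex set in an affine chart. When this set is an ellipsoid, $M$ is a hyperbolic manifold and the holonomy lies in $\PO(d,1)$. Kobayashi~\cite{K1977} showed that a compact real projective manifold is proper convex exactly when it receives no non-constant projective map from an affine line. Zimmer~\cite{Z2017} studied the projective maps between compact proper convex manifolds. When the target is strictly convex, he proved that a non-constant projective map is determined by its homotopy class.

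It is natural to ask whether convexity, and with it the existence of projective maps, can be read off from the holonomy. For surfaces the answer is no, even for the holonomy of a hyperbolic structure. The main result of this paper shows that for such holonomy the answer is yes in every higher dimension.

\begin{theorem}\label{thm:main}
Suppose $M$ is a compact real projective manifold of dimension $d \geq 3$ whose holonomy preserves an ellipsoid. Then $M$ is projectively equivalent to one of the following:
\begin{enumerate}
\item a compact hyperbolic manifold,
\item the sphere $\Sb^d$ or the projective space $\Pb(\Rb^{d+1})$,
\item a Hopf manifold $\ip{\gamma} \backslash (\Rb^d \setminus \{0\})$, where
\begin{align*}
\gamma(u,b) = (\lambda^{-1} R u, \lambda^{-2} b), \qquad (u,b) \in \Rb^{d-1} \times \Rb,
\end{align*}
for some $\lambda > 1$ and $R \in \Ort(d-1)$.
\end{enumerate}
\end{theorem}

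All of these occur. In the third case $\gamma$ preserves the paraboloid $4b = \abs{u}^2$, which is an ellipsoid in another affine chart, and every loxodromic isometry of hyperbolic space has this form.

Two families of examples show the role of the hypotheses. First, let $S$ be a compact hyperbolic surface. One can cut $S$ along a simple closed geodesic and insert a projective annulus without changing the holonomy. This operation, called \emph{grafting}, produces infinitely many non-convex structures with the holonomy of $S$; see Sullivan and Thurston~\cite{ST1983} and Goldman~\cite{G1987}. So Theorem~\ref{thm:main} fails for $d=2$. Second, pull the Hopf fibration $\Sb^3 \to \Pb(\Cb^2)$ back by the developing map of a complex projective structure on $S$. The quotient is a compact non-convex real projective $3$-manifold with non-elementary holonomy in $\SL_2(\Cb)$, a group locally isomorphic to $\PO(3,1)$. So the theorem depends on the representation and not just on the rank of the group.

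\begin{corollary}\label{cor:unique}
Suppose $M$ is a compact manifold of dimension at least three and $\pi_1(M)$ is not cyclic. A real projective structure on $M$ is hyperbolic if and only if its holonomy preserves an ellipsoid. Up to diffeomorphisms homotopic to the identity, there is at most one such structure.
\end{corollary}

The theorem also determines which subgroups of $\PO(d,1)$ are holonomy groups. For instance, non-discrete groups, non-elementary Schottky groups and non-uniform lattices never are.

\begin{corollary}\label{cor:groups}
Suppose $d \geq 3$. A subgroup of $\PO(d,1)$ is the holonomy group of a compact real projective $d$-manifold if and only if it is trivial, is generated by a loxodromic element, or is a torsion-free co-compact lattice.
\end{corollary}

Next, we get an existence statement to go with the uniqueness theorem in~\cite{Z2017}. The domain is not assumed to be convex.

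\begin{corollary}\label{cor:maps}
Suppose $M$ is a compact real projective manifold and $N$ is a compact hyperbolic manifold, both of dimension $d \geq 3$. Let $h : \pi_1(M) \to \pi_1(N) \leq \PO(d,1)$ be a homomorphism with non-cyclic image. If the holonomy of $M$ is conjugate to $h$, then $h$ is induced by a projective covering map $M \to N$. This is the only projective map in its homotopy class.
\end{corollary}

\subsection{Outline of the proof}

We lift the developing map to the sphere $\Sb^d$ of rays in $\Rb^{d+1}$. There the holonomy preserves two antipodal copies $\pm\Omega$ of hyperbolic space, and between them lies de Sitter space. The part of $M$ that develops into $\Omega$ consists of convex co-compact hyperbolic manifolds. Suppose $\Delta \backslash \Omega$ is one of them and is not compact. Let $\Lambda \subset \partial\Omega$ be the limit set of $\Delta$, and suppose that it is non-empty. The hyperplane tangent to $\Omega$ at a point of $\Lambda$ bounds an open hemisphere containing $\Omega$. Let $W$ be the intersection of these hemispheres.

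We first show that the developing map has an inverse over all of $W$. Since $M$ is compact, this inverse extends over part of $\partial W$, and $\Delta$ acts co-compactly on that part. The next result says that this is almost never possible. It is the step that separates surfaces from higher dimensional manifolds.

\begin{proposition}\label{prop:horizon}
Suppose $d \geq 3$ and $\Delta$ is a non-trivial torsion-free convex co-compact group of isometries of $\Omega$. If $\Delta$ acts properly discontinuously and co-compactly on a non-empty open subset of $\partial W$, then $\Delta$ is cyclic.
\end{proposition}

When $\Delta$ is cyclic we continue the inverse beyond $\partial W$ and find that $M$ is a Hopf manifold.

\subsection{Earlier work}

Projective structures on surfaces with Fuchsian holonomy were studied by Goldman~\cite{G1987}, and all real projective structures on compact surfaces were classified by Choi and Goldman~\cite{CG1997}. In higher dimensions, the theorems of Koszul~\cite{K1968} and Benoist~\cite{B2005} describe the holonomies of the convex structures on a given manifold. Riolo, Seppi and Slavich~\cite{RSS2026} determine the compact locally symmetric spaces that virtually carry a convex structure. These results do not address non-convex structures with the same holonomy. The decomposition of a projective manifold into a hyperbolic part, a de Sitter part and a hypersurface between them is the flat case of the structures studied by \v{C}ap, Gover and Hammerl~\cite{CGH2012}.

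The case of Theorem~\ref{thm:main} in which the developing map takes values in de Sitter space is known, and we will use it.

\begin{theorem}\label{thm:klingler}\cite{CM1962,K1996}
No compact manifold of dimension at least three has a Lorentzian metric of constant positive curvature.
\end{theorem}

Here Klingler~\cite{K1996} proved that such a metric is complete, and Calabi and Markus~\cite{CM1962} proved that there are no compact complete examples.

Several ideas in our proof come from elsewhere. Lemma~\ref{lem:piece} is a standard completeness argument; compare~\cite{G1987,KP1986}. Following charts of uniform size along an incomplete path is the method of Fried~\cite{F1980} and Carri\`ere~\cite{C1989}. The set $W$ is a domain of dependence of the kind used by Mess~\cite{M2007} and Scannell~\cite{S1999}. Proposition~\ref{prop:horizon} is suggested by Hawking's argument that a compact horizon cannot expand~\cite{HE1973}. Since $\partial W$ is not smooth, we replace his area computation with a counting argument.

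\subsection{Other strictly convex domains}

One would like to know whether holonomy determines the structure for every compact strictly convex manifold of dimension at least three. We do not answer this when the domain is not an ellipsoid. The proof of Proposition~\ref{prop:horizon} uses that, for a null vector $\xi$, the space $\xi^\perp/\Rb\xi$ has an invariant Euclidean metric. We know of no substitute for this when the holonomy is Zariski dense.

\section{Notation}

We write $[v] \in \Sb^d$ for the ray through $v \in \Rb^{d+1}\setminus\{0\}$. When only the ray or a sign matters, we use the same letter for a ray and for a vector spanning it. A \emph{segment} is an arc of a great circle of length less than $\pi$. Let
\begin{align*}
\ip{v,w} = v_1w_1 + \dots + v_dw_d - v_{d+1}w_{d+1}, \qquad q(v) = \ip{v,v},
\end{align*}
and let $\Cc = \{ q<0,\ v_{d+1}>0\}$. We identify $\Omega = [\Cc]$ with the hyperboloid $\Cc \cap \{q=-1\}$ and write $\dist$ for its hyperbolic metric. We identify \emph{de Sitter space} $\dS = [\{q>0\}]$ with $\{q=1\}$. Finally, $o=(0,\dots,0,1) \in \Omega$, and $G$ is the index two subgroup of $\Ort(d,1)$ that preserves $\Cc$.

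\section{Developing maps and uniform charts}\label{sec:charts}

\subsection{A family of norms}

Each $p \in \Omega$ determines a Euclidean norm
\begin{align*}
\norm{v}_p^2 = q(v) + 2\ip{v,p}^2 .
\end{align*}
These norms are $G$-equivariant and satisfy
\begin{align*}
\norm{p}_p = 1, \qquad \norm{v}_p \geq \abs{\ip{v,p}}, \qquad \norm{v}_p^2 \geq q(v).
\end{align*}
We abbreviate $\norm{\cdot}_o$ to $\norm{\cdot}$. A unit speed geodesic in $\Omega$ has the form $p_r = (e^r \xi + e^{-r}\eta)/2$, where $\xi, \eta \in \partial\Cc$ and $\ip{\xi,\eta}=-2$. If $u$ is orthogonal to $\xi$ and $\eta$, then
\begin{align}\label{eq:geodesic}
\norm{a\xi + u + b\eta}_{p_r}^2 = 2a^2e^{-2r} + q(u) + 2b^2e^{2r}.
\end{align}
Since $\norm{p}_{p'}^2 = \cosh (2\dist(p,p'))$, it follows that
\begin{align}\label{eq:compare}
\norm{v}_p \leq e^{\dist(p,p')}\norm{v}_{p'} \quad \text{and} \quad e^{\dist(p,p')} \leq 2\norm{p}_{p'}.
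\end{align}

\subsection{Sections}

Suppose $M$ is as in Theorem~\ref{thm:main}. The developing map lifts to a local diffeomorphism $\dev : \wt{M} \to \Sb^d$, and the holonomy lifts to a homomorphism $\hol$ into the group of matrices with determinant $\pm 1$. After a change of coordinates $\hol$ takes values in $\Ort(d,1)$. Let $\Gamma = \hol^{-1}(G)$. This subgroup has index at most two in $\pi_1(M)$, so it acts co-compactly on $\wt{M}$. We let $\Gamma$ act on $\Sb^d$ through $\hol$. This notation is fixed for the rest of the paper.

A \emph{section} over $A \subset \Sb^d$ is a continuous map $\sigma : A \to \wt{M}$ with $\dev \circ \sigma = \Id$. Two sections over a connected set that agree at one point agree everywhere. A section over an open set has open image.

Give $\wt{M}$ the lift of a Riemannian metric on $M$. Since $\Omega$ is contractible, there is a continuous $\Gamma$-equivariant map $f : \wt{M} \to \Omega$. For $x \in \wt{M}$ with $\dev(x) = [y]$, consider the convex neighborhood
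\begin{align*}
B(x) = \left\{ [y+v] : \norm{v}_{f(x)} < 2\epsilon \norm{y}_{f(x)} \right\}
\end{align*}
of $\dev(x)$. By equivariance and co-compactness, we can fix $\epsilon \in (0,1/2)$ so that the following holds for every $x$: there is a section over $B(x)$ that passes through $x$ and whose image lies within distance one of $x$.

\begin{lemma}\label{lem:dichotomy}
Suppose $x_n \in \wt{M}$ and $y_n = \dev(x_n)$ converges to $y \in \dS$. Then, for large $n$, the set $B(x_n)$ contains $[y_n + t f(x_n)]$ whenever $\abs{t} \leq \epsilon$. Moreover, after passing to a subsequence, either
\begin{enumerate}
\item some neighborhood of $y$ is contained in every $B(x_n)$, or
\item $f(x_n)$ converges to a point $\zeta \in \partial\Omega$ with $\ip{y,\zeta}=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z_n = f(x_n)$ and normalize so that $q(y_n)=1$. Then $\norm{y_n}_{z_n} \geq 1 = \norm{z_n}_{z_n}$, which gives the first assertion.

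By~\eqref{eq:compare} we have $\norm{v}_{z_n} \leq 2\norm{z_n}\norm{v}$. So if $\norm{y_n}_{z_n} \geq c\norm{z_n}$ along a subsequence for some $c>0$, then $B(x_n)$ contains $[y_n+v]$ whenever $\norm{v} < c\epsilon$, and (1) holds. Otherwise $\norm{y_n}_{z_n}/\norm{z_n} \to 0$. Then $\norm{z_n} \to \infty$ and $\ip{y_n,z_n}/\norm{z_n} \to 0$, so (2) holds along a subsequence.
\end{proof}

The lemma will be used together with the following observation.

\begin{lemma}\label{lem:bounded}
Suppose $\sigma$ is a section over an open set $A$ and $x_n = \sigma(y_n)$. Suppose that $y_n$ and $w_n$ lie in a connected subset of $A \cap B(x_n)$, and that $w_n$ converges to a point of $A$. Then the sequence $x_n$ is bounded.
\end{lemma}

\begin{proof}
On this connected set $\sigma$ agrees with the section over $B(x_n)$ through $x_n$. So $x_n$ is within distance one of the convergent sequence $\sigma(w_n)$.
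\end{proof}

\section{The hyperbolic pieces}\label{sec:pieces}

Recall that a discrete group $\Delta \leq G$ with limit set $\Lambda \subset \partial\Omega$ acts properly discontinuously on $\overline{\Omega} \setminus \Lambda$. It is \emph{convex co-compact} if the quotient is compact. Suppose that $\Delta$ is also torsion-free and non-trivial. We will use the following standard facts; see~\cite{B1993}. Every non-trivial element is loxodromic. The set $\Lambda$ has at least two points, and loxodromic fixed points are dense in it. The stabilizer of a point of $\Lambda$ is trivial or infinite cyclic. Finally, $\Delta$ acts co-compactly on the convex hull of $\Lambda$ in $\Omega$.

In this section and the next, $U$ is a connected component of $\dev^{-1}(\overline{\Omega})$ and $\Delta$ is its stabilizer in $\Gamma$.

\begin{lemma}\label{lem:piece}
The holonomy identifies $\Delta$ with a torsion-free convex co-compact subgroup of $G$. If $\Lambda$ is its limit set, then $\dev$ maps $U$ homeomorphically onto $\overline{\Omega}\setminus\Lambda$.
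\end{lemma}

\begin{proof}
The set $\dev^{-1}(\overline{\Omega})$ is a closed $\Gamma$-invariant submanifold with boundary, of codimension zero. So $\Delta$ acts co-compactly on $U$, and the interior $U^\circ$ is connected.

Let $x \in U^\circ$ and $p = \dev(x)$. By~\eqref{eq:compare}, every $p' \in \Omega$ satisfies
\begin{align*}
\norm{p'-p}_{f(x)} \leq 2\norm{p}_{f(x)}\norm{p'-p}_p .
\end{align*}
So $B(x)$ contains a hyperbolic ball about $p$ whose radius does not depend on $x$. Hence the hyperbolic metric pulled back to $U^\circ$ is complete. Therefore $\dev : U^\circ \to \Omega$ is a covering map, and so a diffeomorphism.

If two points of $U$ have the same image, then the local inverses of $\dev$ through them both agree with $(\dev|_{U^\circ})^{-1}$ on the nearby part of $\Omega$. So the two points are equal. Thus $\dev$ maps $U$ homeomorphically onto an open subset $U'$ of $\overline{\Omega}$ containing $\Omega$.

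Now $\Delta$ acts freely and properly discontinuously on $U'$. So $\hol$ is injective on $\Delta$ with discrete torsion-free image, and $U'$ is disjoint from the limit set $\Lambda$. Finally, $\Delta \backslash U'$ is a compact open subset of the connected Hausdorff space $\Delta \backslash (\overline{\Omega}\setminus\Lambda)$. So $U' = \overline{\Omega}\setminus\Lambda$.
\end{proof}

\section{Extending the inverse of the developing map}\label{sec:extend}

Define
\begin{align*}
W = \left\{ y \in \Sb^d \setminus (-\overline{\Omega}) : \ip{y,\xi} < 0 \text{ for all } \xi \in \Lambda \right\}.
\end{align*}
This is an open $\Delta$-invariant set containing $\overline{\Omega}\setminus\Lambda$. If $\Lambda \neq \emptyset$, then it is the convex set described in the introduction. For $y \in W$ let
\begin{align*}
J(y) = \left\{ [y+c] : c \in \overline{\Cc} \right\}.
\end{align*}
Then $J(y) \subset W$. In particular, $W$ contains the segment from $o$ to each of its points.

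\begin{proposition}\label{prop:extend}
The section $\sigma = (\dev|_U)^{-1}$ extends to a section over $W$.
\end{proposition}

\begin{proof}
Let $\Sc$ be the set of $w \neq -o$ such that the segment from $o$ to $w$ lifts to a path in $\wt{M}$ starting at $\sigma(o)$. This set is open and contains $\overline{\Omega}\setminus\Lambda$. The endpoints of the lifts extend $\sigma$ to a section over $\Sc$. Let
\begin{align*}
W' = \{ y \in W : J(y) \subset \Sc \}.
\end{align*}
Since $\Omega \subset W' \subset \Sc$ and $W$ is connected, it is enough to show that $W'$ is open and closed in $W$.

Suppose $W'$ is not open. Then there are vectors $y_n \to y \in W'$ and $c_n \in \overline{\Cc}$ with $[y_n+c_n] \notin \Sc$. Since $\Sc$ is open and contains $J(y)$, we have $\norm{c_n} \to \infty$. After passing to a subsequence, $[c_n]$ and $[y_n+c_n]$ converge to a point of $\overline{\Omega}\setminus\Sc \subset \Lambda$. Since $y \in W$, this gives $\ip{y_n,c_n} \to -\infty$, and hence
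\begin{align*}
q(y_n+c_n) \leq q(y_n) + 2\ip{y_n,c_n} < 0
\end{align*}
for large $n$. Then $[y_n+c_n] \in \Omega \subset \Sc$, a contradiction.

Now suppose $y \in W$ is a limit of points of $W'$. Since $\Cc$ is open, the set $J^\circ = \{[y+c] : c \in \Cc\}$ is contained in $\Sc$. Fix $w \in J(y)$. We must show that $w \in \Sc$, so we may assume that $w \in \dS$. Let $w_n = [w + o/n] \in J^\circ$ and $x_n = \sigma(w_n)$. We claim that $x_n$ has a bounded subsequence.

Apply Lemma~\ref{lem:dichotomy}. In case (1), there is a fixed $m$ such that $B(x_n)$ contains the segment from $w_n$ to $w_m$ for all large $n$. This segment lies in $J^\circ$, so Lemma~\ref{lem:bounded} applies. In case (2), we have $\zeta \notin \Lambda$, because $w \in W$ and $\ip{w,\zeta}=0$. So $\zeta \in \Sc$. The segment from $w_n$ to $[w_n + \epsilon f(x_n)]$ lies in $J^\circ \cap B(x_n)$, and its second endpoint converges to $\zeta$. So Lemma~\ref{lem:bounded} applies again.

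Thus a subsequence of $x_n$ converges to a point over $w$. A local inverse of $\dev$ through that point completes the lift of the segment from $o$ to $w$. So $w \in \Sc$ and $y \in W'$.
\end{proof}

The extended section is $\Delta$-equivariant, since $W$ is connected. Next we use the compactness of $M$ to extend it to part of the boundary.

\begin{proposition}\label{prop:frontier}
There is an open $\Delta$-invariant subset $\Oc \subset \partial W$ such that $\sigma$ extends to an equivariant homeomorphism from $W \cup \Oc$ onto the closure of $\sigma(W)$ in $\wt{M}$. The group $\Delta$ acts properly discontinuously and co-compactly on $W \cup \Oc$.
\end{proposition}

\begin{proof}
Let $D = \sigma(W)$. Suppose $\gamma \in \Gamma$ and $x \in D \cap \gamma D$. The segment from $\dev(x)$ to $o$ lies in both $W$ and $\gamma W$, so its lift starting at $x$ ends in $U \cap \gamma U$. Hence $\gamma \in \Delta$. Thus distinct $\Gamma$-translates of $D$ are disjoint, and $\Delta$ is the stabilizer of $D$.

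We claim that these translates form a locally finite family. Let $s$ be a section over a small round ball $B \subset \Sb^d$, and let $B'$ be the concentric ball of half the radius. Choose $\delta>0$ so that, for every unit vector $w$ with $[w] \in B'$, the connected set
\begin{align*}
A_w = \left\{ [w+c] : c \in \overline{\Cc},\ \norm{c} < \delta \right\}
\end{align*}
lies in $B$. The volume of $A_w$ is bounded below independently of $w$. If $\gamma D$ contains $s([w])$, then $A_w \subset \gamma W$, and so $\gamma D$ contains $s(A_w)$. Since the translates are disjoint, only finitely many of them meet $s(B')$. This proves the claim. As $\Gamma$ acts co-compactly on $\wt{M}$, it follows that $\Delta$ acts co-compactly on $\overline{D}$.

The set $W$ is either convex or the complement of a closed round ball. So each point of $\overline{W}$ has arbitrarily small neighborhoods $V$ with $V \cap W$ connected. Let $x \in \overline{D}$, and let $s$ be a section through $x$ over such a neighborhood $V$ of $\dev(x)$. The image of $s$ meets $D$, so $s = \sigma$ on $V \cap W$. Therefore $s(V \cap \overline{W}) \subset \overline{D}$, and $x$ is determined by $\dev(x)$. So $\dev$ maps $\overline{D}$ homeomorphically onto an open subset $W \cup \Oc$ of $\overline{W}$.
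\end{proof}

\section{Proof of Proposition~\ref{prop:horizon}}\label{sec:horizon}

This section does not involve $M$. We prove the following more precise statement.

\begin{proposition}\label{prop:horizon2}
Suppose $d \geq 3$ and $\Delta \leq G$ is a non-trivial torsion-free convex co-compact group with limit set $\Lambda$. Suppose $\Delta$ acts properly discontinuously and co-compactly on a non-empty open subset $\Oc \subset \partial W$. Then $\Lambda$ consists of two points and $\Delta$ is cyclic. Moreover, the two points can be labelled $\xi,\eta$ so that $\Oc$ contains
\begin{align*}
L = \left\{ u + s\xi : q(u)=1,\ \ip{u,\xi}=\ip{u,\eta}=0,\ s>0 \right\}.
\end{align*}
\end{proposition}

A point $y$ lies in $\partial W$ exactly when $\ip{y,\xi} \leq 0$ for all $\xi \in \Lambda$, with equality for at least one $\xi$. We call such a $\xi$ a \emph{contact point} of $y$. If $\ip{y,\xi}=0$, then either $y \in \dS$ or $y = \pm\xi$. The point $-\xi$ is not in $\overline{W}$, since $\Lambda$ has at least two points. Also $\Oc \cap \Lambda = \emptyset$, since a non-empty open subset of $\Lambda$ contains a loxodromic fixed point. So $\Oc \subset \dS$, and we represent its points by vectors with $q=1$.

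Let $K \subset \Omega$ be the convex hull of $\Lambda$. Notice that
\begin{align}\label{eq:sign}
\ip{y,p} \leq 0 \quad \text{for all } y \in \overline{W} \text{ and } p \in K.
\end{align}
Since $\Delta$ acts freely and properly discontinuously on $\Oc$ and $K$ is contractible, there is a continuous equivariant map $z : \Oc \to K$. By co-compactness there are constants $C \geq 1$ and $\epsilon_0 \in (0,1)$ such that every $y \in \Oc$ has the following two properties:
\begin{enumerate}
\item[(U1)] $\norm{y}_{z(y)} \leq C$.
\item[(U2)] If $y' \in \partial W \cap \dS$ and $\norm{y'-y}_{z(y)} \leq \epsilon_0$, then $y' \in \Oc$ and
\begin{align*}
\dist(z(y),z(y')) \leq 1.
\end{align*}
\end{enumerate}

A \emph{contact pair} $(y,\xi)$ consists of a point $y \in \Oc$ and a contact point $\xi$ of $y$, represented by the vector with $\ip{\xi,z(y)}=-1$. Its \emph{ray} is the unit speed geodesic ray $(p_r)_{r \geq 0}$ from $z(y)$ to $\xi$. This ray lies in $K$. For $s \geq 0$, the vector $y_s = y + s\xi$ lies in $\partial W \cap \dS$. Our first lemma says that this null line stays in $\Oc$ and that its image under $z$ follows the ray.

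\begin{lemma}\label{lem:generator}
There is a constant $C_1$ such that, for every contact pair $(y,\xi)$ and every $s \geq 0$, we have $y_s \in \Oc$ and
\begin{align*}
\dist\left( z(y_s), p_{\log(1+s)} \right) \leq C_1.
\end{align*}
\end{lemma}

\begin{proof}
All constants in this proof are independent of the pair. When $y_s \in \Oc$, let $h(s) = -\ip{\xi,z(y_s)} > 0$. Then $\norm{\xi}_{z(y_s)} = \sqrt{2}\,h(s)$, so (U2) gives
\begin{align}\label{eq:step}
y_{s'} \in \Oc \ \text{ and } \ \dist(z(y_s),z(y_{s'})) \leq 1 \quad \text{if } s' \geq 0 \text{ and } \abs{s'-s} \leq \frac{\epsilon_0}{2h(s)}.
\end{align}
By~\eqref{eq:sign} and (U1),
\begin{align*}
s\,h(s) \leq -\ip{y,z(y_s)} + s\,h(s) = \abs{\ip{y_s,z(y_s)}} \leq C.
\end{align*}
Since $h(0)=1$, these two facts show that $y_s \in \Oc$ for all $s \geq 0$. They also show that $(1+s)h(s)$ is bounded above.

For a lower bound, suppose first that $s \leq \epsilon_0/(2h(s))$. Then~\eqref{eq:step} applies with $s'=0$, and so $h(s) \geq e^{-1}$. Otherwise $h(s) > \epsilon_0/(2s)$. So $(1+s)h(s)$ is also bounded away from zero.

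Now use the upper half space model in which $\xi = \infty$ and $z(y)$ has height one. The height of $z(y_s)$ is $1/h(s)$, which is comparable to $1+s$. By~\eqref{eq:step} there is a $c>0$ such that $z(y_s)$ moves hyperbolic distance at most one when $1+s$ is multiplied by a factor in $[1,1+c]$. During such a step it moves a Euclidean distance at most a constant times $1+s$. Summing a geometric series, the Euclidean distance from $z(y)$ to $z(y_s)$ is at most a constant times $1+s$. The point $p_{\log(1+s)}$ lies directly above $z(y)$ at height $1+s$, so the lemma follows.
\end{proof}

Next we show that two of these null lines that are close at a late time were also close at the start.

\begin{lemma}\label{lem:shadow}
There are constants $\delta, T, C_2 > 0$ with the following property. Let $(y,\xi)$ and $(y',\xi')$ be contact pairs with rays $p_r$ and $p_r'$. Suppose $t \geq T$ and
\begin{align*}
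\dist(p_t,p_t') \leq 1, \qquad \norm{y'-y}_{p_t} \leq \delta, \qquad \norm{e^t\xi' - e^t\xi}_{p_t} \leq \delta.
\end{align*}
Then $\dist(z(y),z(y')) \leq C_2$.
\end{lemma}

\begin{proof}
Let $A = 2C+2$. Choose $\delta \leq 1/2$ with $e^{C_1}(1+A)\delta \leq \epsilon_0$, and choose $T>0$ with $e^T \geq 4A+2$. Write $p_r = (e^r\xi + e^{-r}\eta)/2$, and decompose vectors as in~\eqref{eq:geodesic}. Thus
\begin{align*}
y'-y = a_0\xi + w_0 \quad \text{and} \quad \xi'-\xi = a_1\xi + w_1,
\end{align*}
where $w_0$ and $w_1$ have no $\xi$-component. By~\eqref{eq:geodesic} we have $\abs{a_0} \leq \delta e^t$ and $\abs{a_1} \leq \delta$, and
\begin{align*}
\norm{w_i}_{p_r} \leq \norm{w_i}_{p_t} \leq \delta \quad \text{for } 0 \leq r \leq t.
\end{align*}
Since $p_0 = z(y) \in K$, the inequality~\eqref{eq:sign} and (U1) give
\begin{align*}
a_0 = \ip{y,p_0} - \ip{y',p_0} + \ip{w_0,p_0} \geq -C-1.
\end{align*}

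Now consider $y'' = y' + A\xi'$. It equals $y_a + w_0 + Aw_1$, where
\begin{align*}
a = a_0 + A(1+a_1) \in [0, e^t-1].
\end{align*}
Let $r = \log(1+a) \in [0,t]$. By Lemma~\ref{lem:generator} and~\eqref{eq:compare},
\begin{align*}
\norm{y''-y_a}_{z(y_a)} \leq e^{C_1}\norm{w_0+Aw_1}_{p_r} \leq \epsilon_0.
\end{align*}
So (U2) gives $\dist(z(y''),p_r) \leq C_1+1$. Applying Lemma~\ref{lem:generator} to $(y',\xi')$ gives $\dist(z(y''),z(y')) \leq C_1 + \log(1+A)$. Hence $\dist(z(y'),p_r) \leq C_3$, where $C_3 = 2C_1+1+\log(1+A)$. On the other hand,
\begin{align*}
t-1 \leq \dist(z(y'),p_t) \leq C_3 + t - r.
\end{align*}
So $r \leq C_3+1$, and $\dist(z(y'),z(y)) \leq 2C_3+1$.
\end{proof}

\begin{lemma}\label{lem:finite}
The points of a compact set $Q \subset \Oc$ have only finitely many contact points in total.
\end{lemma}

\begin{proof}
Suppose not. The set
\begin{align*}
\Phi = \{ \gamma \in \Delta : \dist(\gamma z(Q), z(Q)) \leq C_2 \}
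\end{align*}
is finite and symmetric. So there are contact pairs $(y_i,\xi_i)$, $i \geq 1$, with $y_i \in Q$ and $\gamma[\xi_i] \neq [\xi_j]$ whenever $i \neq j$ and $\gamma \in \Phi$. Let $p^i_r$ be their rays.

Fix a compact set $K_0 \subset K$ whose $\Delta$-translates cover $K$. For each $i$ and $t \geq T$, choose $\gamma_{i,t} \in \Delta$ with $\gamma_{i,t}p^i_t \in K_0$. Since $\ip{y_i,\xi_i}=0$, equation~\eqref{eq:geodesic} gives
\begin{align*}
\norm{y_i}_{p^i_t} \leq \norm{y_i}_{p^i_0} \leq C \quad \text{and} \quad \norm{e^t\xi_i}_{p^i_t} = \sqrt{2}.
\end{align*}
So the triples $\gamma_{i,t}(p^i_t, y_i, e^t\xi_i)$ lie in a compact set that does not depend on $i$ or $t$. Cover this set by finitely many sets, say $m$, so small that any two triples in one of them satisfy the three inequalities of Lemma~\ref{lem:shadow}.

For each $t \geq T$, there are distinct $i,j \leq m+1$ whose triples lie in the same set. By Lemma~\ref{lem:shadow}, the element $\gamma = \gamma_{j,t}^{-1}\gamma_{i,t}$ belongs to $\Phi$. It also satisfies $\dist(\gamma p^i_t, p^j_t) \leq 1$. The same $i$, $j$ and $\gamma$ occur along a sequence $t \to \infty$. So $\gamma[\xi_i] = [\xi_j]$, a contradiction.
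\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:horizon2}]
For $\xi \in \Lambda$ let $F_\xi = \Oc \cap \xi^\perp$. These sets are closed in $\Oc$ and cover it. By Lemma~\ref{lem:finite} they form a locally finite family, so the stabilizer of $\xi$ in $\Delta$ acts co-compactly on $F_\xi$.

Fix $\xi$ with $F_\xi \neq \emptyset$. By Lemma~\ref{lem:generator}, $F_\xi$ contains a null ray converging to $\xi$, so it is not compact. Hence the stabilizer of $\xi$ is generated by a loxodromic element $\gamma$. Let $\eta \in \Lambda$ be its other fixed point, and let $\Sigma$ be the unit sphere in the orthogonal complement of $\xi$ and $\eta$. Every point of $\xi^\perp \cap \dS$ has the form $u+s\xi$ with $u \in \Sigma$ and $s \in \Rb$. After possibly inverting $\gamma$,
\begin{align*}
\gamma(u+s\xi) = Ru + \lambda s\xi
\end{align*}
with $\lambda>1$ and $R$ orthogonal.

Let $y = u+s\xi \in F_\xi$. Since $\ip{y,\eta} \leq 0$, we have $s \geq 0$. Choose $n_k \to \infty$ with $R^{n_k} \to \Id$. Then $\gamma^{-n_k}y \to u$. As the action on $\Oc$ is properly discontinuous, $s>0$. Also $u \in \overline{W}$, so every $\xi' \in \Lambda \setminus\{\xi\}$ satisfies
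\begin{align*}
\ip{y,\xi'} = \ip{u,\xi'} + s\ip{\xi,\xi'} < 0.
\end{align*}
Thus $F_\xi$ is contained in $L$ and is disjoint from all the other $F_{\xi'}$. By local finiteness, $F_\xi$ is open in $\Oc$. Both $\Oc$ and $L$ are topological $(d-1)$-manifolds, so $F_\xi$ is open in $L$ by invariance of domain. It is also closed in $L$, because $\ip{\gamma}$ acts properly discontinuously on $L$ and co-compactly on $F_\xi$.

Since $d \geq 3$, the set $L \cong \Sb^{d-2} \times (0,\infty)$ is connected. So $F_\xi = L$. Letting $s \to 0$ shows that $\Sigma \subset \overline{W}$. As $\Sigma = -\Sigma$, every point of $\Lambda$ is orthogonal to $\Sigma$. Therefore $\Lambda = \{\xi,\eta\}$. Then $\Delta$ is torsion-free and virtually cyclic, and hence cyclic.
\end{proof}

\begin{remark}
When $d=2$ the set $L$ has two components and $F_\xi$ may be just one of them. This is what happens on a grafted surface.
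\end{remark}

\section{Proof of Theorem~\ref{thm:main}}

If the image of $\dev$ lies in $\dS$, then $q$ induces a Lorentzian metric of constant curvature one on $M$, contrary to Theorem~\ref{thm:klingler}. So, after possibly replacing $\dev$ by $-\dev$, the image meets $\overline{\Omega}$. Let $U$, $\Delta$, $\Lambda$, $W$, $\Oc$ and $\sigma$ be as in Sections~\ref{sec:pieces} and~\ref{sec:extend}. \newline

\noindent \textbf{Case 1:} $\Lambda = \partial\Omega$. By Lemma~\ref{lem:piece}, $U$ is open as well as closed. So $\dev$ maps $\wt{M}$ diffeomorphically onto $\Omega$, and $M$ is hyperbolic. \newline

\noindent \textbf{Case 2:} $\Lambda = \emptyset$. Then $\Delta$ is trivial. By Proposition~\ref{prop:frontier}, $W \cup \Oc$ is compact, so it equals $\Sb^d \setminus (-\Omega)$. The connected set $\sigma(-\partial\Omega)$ lies in one component of $\dev^{-1}(-\overline{\Omega})$. By Lemma~\ref{lem:piece}, applied to $-\dev$, this component maps homeomorphically onto $-\overline{\Omega}$. So $\sigma$ extends to a section over $\Sb^d$. Its image is open and compact, and hence $\dev$ is a diffeomorphism onto $\Sb^d$.

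Now $\Gamma$ preserves $U = \dev^{-1}(\overline{\Omega})$, so $\Gamma = \Delta$ is trivial and $\pi_1(M)$ has order at most two. The only linear involution without fixed points on $\Sb^d$ is $-\Id$. So $M$ is $\Sb^d$ or $\Pb(\Rb^{d+1})$. \newline

\noindent \textbf{Case 3:} $\emptyset \neq \Lambda \neq \partial\Omega$. The quotient $\Delta \backslash (\overline{\Omega}\setminus\Lambda)$ is a compact aspherical $d$-manifold with non-empty boundary, so $H_d(\Delta;\Zb/2)=0$. Hence $\Delta$ does not act co-compactly on the contractible manifold $W$. By Proposition~\ref{prop:frontier}, $\Oc$ is non-empty and $\Delta$ acts on it properly discontinuously and co-compactly. So Proposition~\ref{prop:horizon2} applies: $\Lambda = \{\xi,\eta\}$, $\Delta = \ip{\gamma}$, and $L \subset \Oc$.

Normalize so that $\ip{\xi,\eta}=-2$. Identify the hemisphere $\Ab = \{\ip{\cdot,\eta}<0\}$ with $\Rb^{d-1}\times\Rb$ by $(u,b) \mapsto [\xi+u+b\eta]$, where $u$ is orthogonal to $\xi$ and $\eta$. In these coordinates $\xi$ is the origin, and
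\begin{align*}
W = \{b>0\}, \qquad L = \{ b=0,\ u \neq 0\}, \qquad q = \abs{u}^2-4b.
\end{align*}
After possibly inverting $\gamma$, we have $\gamma(u,b) = (\lambda^{-1}Ru,\lambda^{-2}b)$ with $\lambda>1$.

\begin{lemma}\label{lem:hopf}
The restriction of $\sigma$ to $W \cup L$ extends to a section over $\Ab \setminus\{0\}$.
\end{lemma}

\begin{proof}
For $0 \leq t < \infty$ let $P_t = \{ b \leq -t\abs{u}^2\}$, and let $P_\infty = \{u=0,\ b \leq 0\}$. These sets are closed, convex and $\gamma$-invariant, and $P_t \setminus\{0\} \subset \dS$. Let $Z_t$ be the closure of $\Ab \setminus P_t$ in $\Ab\setminus\{0\}$. Thus $Z_0 = W \cup L$ and $Z_\infty = \Ab\setminus\{0\}$. Any extension of $\sigma$ over $Z_t$ or $\Ab \setminus P_t$ is unique and $\gamma$-equivariant, because these sets are connected.

Suppose that $t<\infty$ and $\sigma$ extends over $Z_t$. The map
\begin{align*}
\ip{\gamma} \backslash \dev^{-1}(\Ab\setminus\{0\}) \to \ip{\gamma} \backslash (\Ab\setminus\{0\})
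\end{align*}
is a local homeomorphism of manifolds, and $\sigma$ induces a section of it over the compact set $\ip{\gamma} \backslash Z_t$. Such a section extends to a neighborhood. So $\sigma$ extends over $Z_{t'}$ for some $t'>t$.

Let $t \in (0,\infty]$ be the supremum of the $t'$ for which $\sigma$ extends over $Z_{t'}$. Then $\sigma$ is defined on $\Ab \setminus P_t$. It is enough to show that $\sigma$ extends over $Z_t$, since the previous paragraph then forces $t = \infty$.

Fix $w \in \partial P_t \setminus\{0\}$. For a small ball $V$ about $w$, the set $V \setminus P_t$ is connected; when $t=\infty$ this uses $d \geq 3$. Choose $w_n \in \Ab \setminus P_t$ converging to $w$, and let $x_n = \sigma(w_n)$. We claim that $x_n$ has a bounded subsequence. In case (1) of Lemma~\ref{lem:dichotomy}, this follows from Lemma~\ref{lem:bounded}, applied with the connected set $V \setminus P_t$.

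In case (2), the sets $B(x_n)$ contain segments $I_n \subset \Ab$ with midpoint $w_n$ that converge to a non-trivial segment of the line through $w$ and $\zeta$. Since $P_t$ is convex and $w_n \notin P_t$, one of the two halves of $I_n$ avoids $P_t$. After passing to a subsequence, these halves converge to a non-trivial segment $I$ that starts at $w$ and avoids the interior of $P_t$. We check that $I$ is not contained in $P_t$. If $t<\infty$, this holds because $\partial P_t$ contains no segment. If $t=\infty$, then $P_t$ lies in the line through $\xi$ and $\eta$, and neither $\xi$ nor $\eta$ is orthogonal to $w$. Since $\ip{w,\zeta}=0$, the point $\zeta$ is not on this line. So in both situations $I$ contains a point of $\Ab\setminus P_t$, and Lemma~\ref{lem:bounded} proves the claim.

Thus a subsequence of $x_n$ converges to a point over $w$. A section through that point over a small ball $V$ agrees with $\sigma$ at some $w_n$, and hence on $V \setminus P_t$. So $\sigma$ extends continuously over $Z_t$.
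\end{proof}

The set $\sigma(\Ab\setminus\{0\})$ is open in $\wt{M}$. It is also closed, because $\ip{\gamma}$ acts co-compactly on it and properly discontinuously on $\wt{M}$. So $\dev$ maps $\wt{M}$ diffeomorphically onto $\Ab\setminus\{0\}$. This set contains $\Omega$ and is disjoint from $-\Omega$, so $\Gamma = \pi_1(M)$. Moreover $\dev^{-1}(\overline{\Omega}) = U$, so $\Gamma = \Delta = \ip{\gamma}$. Thus $M$ is a Hopf manifold of the form in Theorem~\ref{thm:main}. \qed

\section{Proof of Corollaries~\ref{cor:unique}, \ref{cor:groups} and~\ref{cor:maps}}

The manifolds in parts (2) and (3) of Theorem~\ref{thm:main} have cyclic fundamental group. This gives the first assertion of Corollary~\ref{cor:unique}, and the second then follows from Mostow rigidity.

The holonomy groups in $\PO(d,1)$ of the manifolds in parts (1), (2) and (3) are, respectively, the torsion-free co-compact lattices, the trivial group, and the groups generated by one loxodromic element. This proves Corollary~\ref{cor:groups}.

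Finally, in the setting of Corollary~\ref{cor:maps} we may choose the developing map so that the holonomy equals $h$. Since the image of $h$ is not cyclic, Theorem~\ref{thm:main} shows that $M$ is hyperbolic. Its holonomy group is Zariski dense in the identity component of $\PO(d,1)$ up to finite index, so it preserves only one ellipsoid. Thus the developing map is an $h$-equivariant projective diffeomorphism from $\wt{M}$ onto $\wt{N}$. It descends to a projective covering map $M \to N$ that induces $h$. Both manifolds are now known to be compact and strictly convex, so by~\cite[Theorem 1.1]{Z2017} no other projective map is homotopic to this one. \qed

\end{document}
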